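\documentclass[10pt,reqno]{article}
\usepackage[textwidth=140mm,textheight=225mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{\textsc{Exponential Lower Bounds\\ for Matrix Factorizations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
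\maketitle

\begin{abstract}
Buchweitz, Greuel and Schreyer conjectured that the size of a nontrivial matrix factorization grows like $2^{n/2}$, where $n$ is the codimension of the singular locus. We prove that the growth is exponential in $n$ for all forms of any fixed degree, over every field and in particular in characteristic zero. The same holds for all isolated hypersurface singularities whose Milnor number is at most exponential in $n$. Beyond quadrics, our base is smaller than the conjectured $\sqrt2$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:1}

Since the work of Eisenbud \cite{Eis}, maximal Cohen--Macaulay modules over a hypersurface have been studied through matrix factorizations of its equation. A matrix factorization of $W$ of size $s$ is a pair of $s\times s$ matrices $A,B$ with $AB=BA=W\cdot I$. For a nondegenerate quadratic form in $n$ variables, the nontrivial ones come from Clifford modules, and the smallest has size $2^{\lfloor (n-1)/2\rfloor}$ \cite{BEH,Kno}.

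In 1987, Buchweitz, Greuel and Schreyer (BGS) conjectured that nothing smaller ever occurs \cite{BGS}. If the singular locus of $W$ has codimension $n$ in the ambient space, every nontrivial matrix factorization should have size at least $2^{\lfloor (n-1)/2\rfloor}$. The companion conjecture predicts that a non-split arithmetically Cohen--Macaulay (ACM) bundle on a smooth hypersurface of $\PP^{n-1}$ has rank at least $2^{\lfloor (n-3)/2\rfloor}$.

Far less has been proved. The generalized principal ideal theorem gives lower bounds that are linear in $n$ \cite{Bru}. Bundles of rank two and three were studied by Kleppe \cite{Kle}, Mohan Kumar--Rao--Ravindra \cite{MRR} and Tripathi \cite{Tri}. Erman \cite{Erm2} established the conjecture for graded factorizations of the generic polynomials of given strength. For finite free resolutions, the analogous bound is Walker's total rank theorem \cite{Wal}, and VandeBogert \cite{Van} recently proved a generalization in characteristic two. These last two results concern complexes that are bounded or carry a flag, which a matrix factorization does not provide. To our knowledge, no superpolynomial lower bound has appeared for arbitrary smooth hypersurfaces of a given degree $d\ge3$, even for complex cubics.

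Our aim is to show that the exponential growth predicted by BGS does take place in every degree. In characteristic zero, our main theorem says that every nontrivial matrix factorization of a form of degree $d$ whose singular locus has codimension $n$ has size
\[ s\ \ge\ \frac{1}{\sqrt{2(d-1)}\;n^{1/4}}\,\exp\Big(\frac{n-1}{4(d-1)}\Big). \]
The form need not be general, and the factorization need not be graded. A similar bound holds in every characteristic. For an arbitrary isolated singularity with Milnor number $\mu$, we obtain a bound of the same kind in which $\mu^{1/n}$ takes over the role of the degree, at the cost of a logarithm. It follows that non-split ACM bundles on smooth complete intersections of fixed multidegree have rank exponential in the dimension.

We do not prove the BGS conjecture itself. Our base equals $\sqrt2$ for quadrics and exceeds $1.139$ for cubics, but it tends to $1$ as $d$ grows.

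The proof combines three known devices. The first is the comparison map from a Koszul complex to an algebra, used for rank estimates by Buchsbaum--Eisenbud \cite{BE} and Allday--Puppe \cite{AP}. The second is the pairing of free complexes with supernatural bundles, due to Eisenbud--Schreyer \cite{ES} and categorified by Eisenbud--Erman \cite{EE}; Erman \cite{Erm1} applied this theory to bound the Betti numbers of modules of small regularity. The third is an extremal problem for polynomials on a set of integers, of the type studied in \cite{BEK,Kra}. The pairing normally relies on a grading and on a first term of the complex, and we have neither. We apply it instead to the endomorphism algebra of the factorization, filtered by the powers of the maximal ideal, and let the identity endomorphism serve as the first term.

Here is the plan.

Section~\ref{sec:2.1} introduces the endomorphism algebra of a matrix factorization, and Section~\ref{sec:2.2} maps a Koszul complex to it. Section~\ref{sec:2.3} removes the singular locus by a linear section.

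In Section~\ref{sec:3.1}, we build test complexes from line bundles on a product of projective lines. In Section~\ref{sec:3.2}, we show that a Koszul complex kills all, or most, of the top cohomology of their truncations.

Section~\ref{sec:4.1} derives an inequality between the size of a matrix factorization and the values of an arbitrary real-rooted polynomial. The main theorem is stated in Section~\ref{sec:4.2} and proved in Section~\ref{sec:4.3}.

\paragraph{Preliminaries}

The ground field $k$ is algebraically closed, of any characteristic. This is no restriction for the main theorem, whose hypotheses and conclusions are unchanged by extension of scalars. We fix $n\ge2$ and put
\[ S=k[x_1,\dots,x_n],\qquad R=k[[x_1,\dots,x_n]],\qquad \mm=(x_1,\dots,x_n)R. \]
The singular locus of a form $W$ in $N$ variables is the common zero set in $k^N$ of $W$ and its partial derivatives.

All complexes are regarded as $\ZZ/2$-graded by parity, and tensor products carry the usual signs. We write $h(P)$ for the total dimension over $k$ of the cohomology of $P$, and $h^\epsilon(P)$ for the dimension in parity $\epsilon$. Both are subadditive in short exact sequences of complexes.

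For a sequence $f=(f_1,\dots,f_n)$ in $S$ or in $R$, the Koszul complex $K(f)$ is the exterior algebra on $e_1,\dots,e_n$ with differential $e_i\mapsto f_i$. If $f$ is a system of parameters of $R$, then $K(f)$ is a free resolution of $R/(f)$.

\section{Matrix factorizations and Koszul complexes}\label{sec:2}

This section collects what we need about matrix factorizations. The material is standard, and we include the short proofs.

\subsection{The endomorphism algebra}\label{sec:2.1}

\begin{defn}
A \textbf{matrix factorization} of $W\in R$ of \textbf{size} $s\ge1$ is a pair $(A,B)$ of $s\times s$ matrices over $R$ with $AB=BA=W\cdot I$. It is \textbf{reduced} if all entries of $A$ and $B$ lie in $\mm$.
\end{defn}

We allow $W=0$. For $0\ne W\in\mm$, a matrix factorization is called \textbf{nontrivial} if it is not isomorphic to a direct sum of copies of $(1,W)$ and $(W,1)$. Every nontrivial matrix factorization has a reduced direct summand \cite{Eis}, so it suffices to bound the size of reduced ones.

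Let $F=R^s\oplus R^s$, with the first summand even and the second odd, and set
\[ D=\begin{pmatrix}0&A\\ B&0\end{pmatrix},\qquad \cA=\End_R(F),\qquad \partial a=Da-(-1)^{|a|}aD. \]
Since $D^2=W$ is central, $\partial^2=0$, and $\cA$ is a differential $\ZZ/2$-graded $R$-algebra. Its even and odd parts are both free of rank $2s^2$. The unit $1\in\cA$ is a cycle and is nonzero modulo $\mm$. If the factorization is reduced, then
\begin{equation}\label{minimal}
\partial\cA\subset\mm\cA .
\end{equation}

\begin{defn}
The \textbf{annihilator} of the matrix factorization is the ideal
\[ J=\{g\in R\mid g\cdot 1=\partial\lambda \text{ for some odd }\lambda\in\cA\}. \]
\end{defn}

\begin{lem}\label{jacobian}
The annihilator contains $W$ and its partial derivatives.
\end{lem}

\begin{proof}
For $\lambda=\left(\begin{smallmatrix}0&A\\0&0\end{smallmatrix}\right)$, we have $D\lambda+\lambda D=W$. Differentiating $D^2=W$ shows that $\lambda=\partial D/\partial x_i$ satisfies $D\lambda+\lambda D=\partial W/\partial x_i$.
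\end{proof}

\subsection{The comparison map}\label{sec:2.2}

\begin{prop}\label{comparison}
For any $f_1,\dots,f_n\in J$, there is an $R$-linear chain map $\kappa:K(f)\to\cA$ with $\kappa(1)=1$.
\end{prop}

\begin{proof}
Choose odd elements $\lambda_i$ with $\partial\lambda_i=f_i$. For $i_1<\dots<i_r$, put
\[ \kappa(e_{i_1}\wedge\dots\wedge e_{i_r})=\lambda_{i_1}\cdots\lambda_{i_r}. \]
As the $f_i$ are central, the Leibniz rule gives
\[ \partial(\lambda_{i_1}\cdots\lambda_{i_r})=\sum_{t=1}^r(-1)^{t-1}f_{i_t}\,\lambda_{i_1}\cdots\widehat{\lambda_{i_t}}\cdots\lambda_{i_r}. \]
The remaining indices are still increasing, so $\kappa$ commutes with the differentials. No commutation relation between the $\lambda_i$ is needed.
\end{proof}

\subsection{Linear sections}\label{sec:2.3}

For an integer $d\ge2$, we set
\begin{equation}\label{delta}
\delta=\begin{cases} d-1 & \text{if $d\ne0$ in $k$},\\ d & \text{if $d=0$ in $k$}.\end{cases}
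\end{equation}

\begin{lem}\label{section}
Let $W$ be a form of degree $d\ge2$ in $N$ variables whose singular locus has codimension at least $n$. Suppose that $W$ has a reduced matrix factorization of size $s$ over $k[[x_1,\dots,x_N]]$. Then there is a reduced matrix factorization of size $s$ over $R$ whose annihilator contains a system of parameters consisting of forms of degree $\delta$.
\end{lem}

\begin{proof}
The singular locus is a cone of dimension at most $N-n$, so a general linear subspace of dimension $n$ meets it only at the origin. Restrict $A$, $B$ and the homotopies of Lemma~\ref{jacobian} to this subspace. We obtain a reduced matrix factorization over $R$. Its annihilator contains the ideal $\mathfrak a\subset S$ generated by the restrictions of $W$ and of all $N$ partial derivatives.

The only zero of $\mathfrak a$ is the origin. Moreover, $\mathfrak a$ is generated by forms of degree at most $\delta$; when $d\ne0$ in $k$, this follows from Euler's identity. Hence the forms of degree $\delta$ in $\mathfrak a$ have no common zero in $\PP^{n-1}$, and the same is true of $n$ general ones among them.
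\end{proof}

\section{Test complexes}\label{sec:3}

\subsection{Line bundles on a product of lines}\label{sec:3.1}

We use the construction by which Eisenbud and Schreyer produce supernatural bundles \cite{ES}. Let $Y=(\PP^1)^{n-1}$, with coordinates $[u_i:v_i]$ on the $i$-th factor, and let $\cL=\cO(1,\dots,1)$. Define sections $y_1,\dots,y_n$ of $\cL$ by
\[ \prod_{i=1}^{n-1}(u_iT+v_i)=\sum_{j=1}^n y_jT^{j-1}. \]
They have no common zero, because a product of nonzero polynomials in $T$ is nonzero.

Fix a finite affine open cover of $Y$ and a point $z=(z_1,\dots,z_{n-1})\in\ZZ^{n-1}$. For $w\in\ZZ$, let $C_w$ be the alternating \v Cech complex of the line bundle
\[ \cO(z_1-1,\dots,z_{n-1}-1)\otimes\cL^{w}. \]
Letting $x_j$ act as multiplication by $y_j$ turns $C=\bigoplus_{w\in\ZZ}C_w$ into a bounded complex of graded $S$-modules. We call $w$ the \textbf{weight}. The differential preserves it, and each $x_j$ raises it by one. Put
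\[ P_z(j)=\prod_{i=1}^{n-1}|z_i-j| . \]

\begin{lem}\label{cech}
\begin{enumerate}
\item For every $j\in\ZZ$, the cohomology of $C_{-j}$ lies in a single degree and has dimension $P_z(j)$.
\item If $f_1,\dots,f_n$ are forms of the same degree with no common zero in $\PP^{n-1}$, then $K(f)\otimes_SC$ is acyclic.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The cohomology of $\cO(a-1)$ on $\PP^1$ lies in a single degree and has dimension $|a|$. Apply the K\"unneth formula.

(b) The sections $f_i(y_1,\dots,y_n)$ have no common zero on $Y$. Their Koszul complex, twisted by any line bundle, is therefore an exact complex of coherent sheaves. It stays exact after taking sections over an affine open set. Thus $K(f)\otimes_SC$ is the total complex of a bounded double complex with exact rows.
\end{proof}

\subsection{Truncations}\label{sec:3.2}

For integers $a\le b$, let $C_{\ge a}\subset C$ be the subcomplex of weights at least $a$, and let $C_{[a,b]}=C_{\ge a}/C_{\ge b+1}$. The latter is killed by a power of $(x_1,\dots,x_n)$, so it is a complex of $R$-modules. We identify $C_w$ with $C_{[w,w]}$, on which $\mm$ acts by zero.

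Let $f$ be a system of parameters of $R$, and let $L\ge n$ be an integer. Since $1\in K(f)$ is a cycle, $c\mapsto1\otimes c$ defines a $k$-linear map
\[ \theta:H(C_0)\longrightarrow H\big(K(f)\otimes_RC_{[-L,0]}\big). \]

\begin{prop}\label{death}
\begin{enumerate}
\item If the $f_i$ are forms of degree $\delta$ and $L=n\delta$, then $\theta=0$.
\item In general, if $\mu=\dim_kR/(f)$, then
\[ \rank\theta\le2^n\mu\sum_{j=L-n+1}^{L}P_z(j). \]
\end{enumerate}
\end{prop}

\begin{proof}
(a) Give each $e_i$ the weight $\delta$, so that the differential of $K(f)\otimes_SC$ preserves weights. The part of weight zero is
\[ \bigoplus_{i=0}^n\Lambda^i(k^n)\otimes_kC_{-i\delta}. \]
It is acyclic by Lemma~\ref{cech}(b), and it is contained in $K(f)\otimes_SC_{\ge-L}$. For a cycle $c\in C_0$, the element $1\otimes c$ is therefore a boundary in $K(f)\otimes_SC_{\ge-L}$. So is its image in $K(f)\otimes_RC_{[-L,0]}$.

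(b) Now $K(f)$ is a complex of free $R$-modules. A cycle of $C_0$ is also a cycle of $C_{\ge-L}$, so $\theta$ factors through the cohomology of $K(f)\otimes_SC_{\ge-L}$. As $R$ is flat over $S$, this complex computes $R/(f)\otimes^{\mathbf L}_SC_{\ge-L}$. The $S$-module $R/(f)$ has a filtration with $\mu$ successive quotients equal to $k$, and $k$ is resolved by $K(x)=K(x_1,\dots,x_n)$. Hence
\begin{equation}\label{length}
\rank\theta\le\mu\cdot h\big(K(x)\otimes_SC_{\ge-L}\big).
\end{equation}

The part of weight $w$ of $K(x)\otimes_SC_{\ge-L}$ is the sum of the terms $\Lambda^i(k^n)\otimes C_{-j}$ with $i-j=w$ and $j\le L$. If $w\ge n-L$, the condition $j\le L$ is automatic, and this part is acyclic by Lemma~\ref{cech}(b). If $w<n-L$, then $j=i-w\ge L-n+1$ in every term. Filter these remaining parts by exterior degree. Each pair $(i,j)$ occurs in only one weight, so Lemma~\ref{cech}(a) gives
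\[ h\big(K(x)\otimes_SC_{\ge-L}\big)\le\sum_{i=0}^n\binom ni\sum_{j=L-n+1}^LP_z(j). \]
Together with \eqref{length}, this proves (b).
\end{proof}

\section{From test complexes to the size of a factorization}\label{sec:4}

\subsection{The basic inequality}\label{sec:4.1}

Throughout this subsection, $\cA$ is the endomorphism algebra of a reduced matrix factorization of size $s$ over $R$. Consider the map
\[ \iota:H(C_0)\longrightarrow H\big(\cA\otimes_RC_{[-L,0]}\big),\qquad [c]\longmapsto[1\otimes c]. \]
A class of weight zero can only be killed by classes of lower weight, and the next lemma counts these.

\begin{lem}\label{kernel}
We have $\dim\ker\iota\le2s^2\sum_{j=1}^LP_z(j)$.
\end{lem}

\begin{proof}
By \eqref{minimal}, the differential of $\cA$ acts by zero on $\cA\otimes_RC_w$. Therefore
\begin{equation}\label{slice}
H(\cA\otimes_RC_w)=(\cA/\mm\cA)\otimes_kH(C_w).
\end{equation}
In particular, $h^\epsilon(\cA\otimes_RC_{-j})=2s^2P_z(j)$ for each parity $\epsilon$. Since $\cA$ is free, the weight filtration of $C_{[-L,-1]}$ yields
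\begin{equation}\label{lower}
h^\epsilon\big(\cA\otimes_RC_{[-L,-1]}\big)\le2s^2\sum_{j=1}^LP_z(j).
\end{equation}

As $1\notin\mm\cA$, formula \eqref{slice} also shows that $[c]\mapsto[1\otimes c]$ embeds $H(C_0)$ in $H(\cA\otimes_RC_0)$. By Lemma~\ref{cech}(a), the image lies in a single parity. Now consider the exact sequence
\[ 0\to\cA\otimes_RC_0\to\cA\otimes_RC_{[-L,0]}\to\cA\otimes_RC_{[-L,-1]}\to0. \]
The kernel of $\iota$ embeds in the image of the connecting homomorphism, restricted to one parity. The claim follows from \eqref{lower}.
\end{proof}

\begin{prop}\label{basic}
Suppose that the annihilator contains a system of parameters $f$. Let $p$ be a real polynomial of degree $n-1$ all of whose roots are real.
\begin{enumerate}
\item If the $f_i$ are forms of degree $\delta$, then
\[ |p(0)|\le2s^2\sum_{j=1}^{n\delta}|p(j)|. \]
\item In general, if $\mu=\dim_kR/(f)$, then for every integer $L\ge n$,
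\[ |p(0)|\le2s^2\sum_{j=1}^{L}|p(j)|+2^n\mu\sum_{j=L-n+1}^{L}|p(j)|. \]
\end{enumerate}
\end{prop}

\begin{proof}
We may take $p$ monic, with roots $z=(z_1,\dots,z_{n-1})\in\RR^{n-1}$.

Assume first that $z\in\ZZ^{n-1}$, so that $|p(j)|=P_z(j)$. With $\kappa$ as in Proposition~\ref{comparison}, we have $\iota=H(\kappa\otimes1)\circ\theta$. Hence
\[ P_z(0)=\dim\ker\iota+\rank\iota\le\dim\ker\iota+\rank\theta. \]
Both inequalities now follow from Lemma~\ref{kernel} and Proposition~\ref{death}.

For integers $a$ and $j$, the function $t\mapsto|t-j|$ is affine on $[a,a+1]$. On each unit cube with integral vertices, both sides of either inequality are therefore affine in each $z_i$ separately. An inequality between such functions holds on the cube as soon as it holds at the vertices.
\end{proof}

\subsection{Main theorem}\label{sec:4.2}

An element $0\ne W\in\mm^2$ has an \textbf{isolated singularity} if the ideal generated by $W$ and its partial derivatives is $\mm$-primary. We then write $\mu(W)$ for the Hilbert--Samuel multiplicity of this ideal. In characteristic zero, $W$ is integral over the ideal of its partial derivatives \cite[Chapter~7]{HS}, so $\mu(W)$ is the Milnor number.

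\begin{thm}\label{main}
\begin{enumerate}
\item Let $W$ be a form of degree $d\ge2$, in any number of variables, whose singular locus has codimension at least $n$. Let $\delta$ be as in \eqref{delta}. Then the size $s$ of every nontrivial matrix factorization of $W$ over the power series ring satisfies
\begin{equation}\label{mainA}
s^2\ \ge\ \frac{\sqrt{2n-1}}{2n\delta}\,\prod_{i=1}^{n-1}\Big(\frac{n\delta+i}{n\delta-i}\Big)^{1/2}\ \ge\ \frac{1}{2\delta\sqrt n}\,\exp\Big(\frac{n-1}{2\delta}\Big).
\end{equation}
\item Let $W\in k[[x_1,\dots,x_n]]$ have an isolated singularity, and put $\tau=\mu(W)^{1/n}$. Then the size $s$ of every nontrivial matrix factorization of $W$ satisfies
\begin{equation}\label{mainB}
s^2\ \ge\ \frac{1}{125\,\tau}\,\exp\Big(\frac{n}{80\,\tau\log(2e\tau)}\Big).
\end{equation}
\end{enumerate}
\end{thm}

A vector bundle $\cE$ on a projective variety $X$ is \textbf{ACM} if $H^i(X,\cE(j))=0$ for all $j$ and all $0<i<\dim X$. It is \textbf{split} if it is a direct sum of line bundles $\cO_X(j)$.

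\begin{cor}\label{acm}
Let $X\subset\PP^{N-1}$ be a smooth complete intersection of $c\ge1$ hypersurfaces with degrees between $2$ and $d$. Assume that $\dim X\ge1$, and put $n=\dim X+2$. Then every non-split ACM bundle $\cE$ on $X$ satisfies
\[ \rank\cE\ \ge\ \frac{2^{1-c}}{\deg X\cdot\sqrt{2d}\;n^{1/4}}\,\exp\Big(\frac{n-1}{4d}\Big). \]
\end{cor}

\begin{proof}
Let $W_1,\dots,W_c$ be the equations of $X$, and let $Q$ be the local ring of $k^N$ at the origin. The graded module $\bigoplus_jH^0(X,\cE(j))$ is maximal Cohen--Macaulay and not free over the coordinate ring of $X$. Its localization $M$ thus has infinite projective dimension over $Q/(W_1,\dots,W_c)$.

Let $V$ consist of $0$ and of those nonzero $k$-linear combinations $W$ of the $W_i$ for which $M$ has infinite projective dimension over $Q/(W)$. By the theory of support varieties \cite{Avr,AB}, $V$ is a closed cone, and it is nonzero because $M$ has infinite projective dimension. As $M$ comes from a graded module, $V$ is stable under $W(x)\mapsto W(tx)$ for $t\in k^\times$. Hence $V$ contains the component of lowest degree of each of its nonzero elements. We may therefore choose a nonzero form $W\in V$.

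This form can be taken as one of $c$ equations defining $X$. Since $X$ is smooth, the singular locus of $W$ meets the cone over $X$ only at the origin. That cone is cut out in $\{W=0\}$ by $c-1$ equations. So the singular locus has dimension at most $c-1$, and codimension at least $N-c+1=n$.

Let $\beta$ be the sum of the Betti numbers of $M$ over $Q$. Reducing modulo $N-c$ general linear forms gives a module of length $\deg X\cdot\rank\cE$ with the same Betti numbers over a regular local ring of dimension $c$. Computing them with the Koszul complex, we get $\beta\le2^c\deg X\cdot\rank\cE$.

The even and the odd Betti numbers of $M$ over $Q$ both add up to $\beta/2$. The Shamash construction therefore gives a free resolution of $M$ over $Q/(W)$ whose terms have rank at most $\beta/2$, and the minimal resolution is eventually given by a reduced matrix factorization of $W$ \cite{Eis}. Its size is at most $\beta/2$. Apply Theorem~\ref{main}(a), noting that $\delta\le d$ and that the last expression in \eqref{mainA} decreases with $\delta$.
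\end{proof}

\begin{rmk}
For $L=n\delta$, we have
\[ \prod_{i=1}^{n-1}\frac{L+i}{L-i}=\frac{(L+n-1)!\,(L-n)!}{L!\,(L-1)!}. \]
For fixed $\delta$, Stirling's formula and \eqref{mainA} then give $s\ge n^{-O(1)}\,b_\delta^{\,n}$, where
\[ b_\delta=\bigg(\frac{(\delta+1)^{\delta+1}(\delta-1)^{\delta-1}}{\delta^{2\delta}}\bigg)^{1/4}. \]
The value $b_1=\sqrt2$ is the exact growth rate for quadrics. For cubics in characteristic different from $3$, we get $b_2=(27/16)^{1/4}>1.139$. The BGS conjecture asks for the base $\sqrt2$ in every degree, and this remains open.
\end{rmk}

\subsection{Proof of the main theorem}\label{sec:4.3}

It remains to choose the polynomial $p$ in Proposition~\ref{basic}. It should be large at $0$ and small at the positive integers up to $L$. We take it from two classical families of discrete orthogonal polynomials. In both cases, the roots are real because the polynomials are orthogonal for a positive measure on the line.

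\begin{lem}\label{gram}
For every integer $L\ge n$, there is a real-rooted polynomial $p$ of degree $n-1$ such that
\[ \frac{|p(0)|}{\sum_{j=1}^L|p(j)|}\ \ge\ \frac{\sqrt{2n-1}}{L}\prod_{i=1}^{n-1}\Big(\frac{L+i}{L-i}\Big)^{1/2}. \]
\end{lem}

\begin{proof}
Put $r=n-1$, and let $\Delta$ be the forward difference operator. The discrete Chebyshev polynomial
\[ t(x)=r!\,\Delta^rG(x),\qquad G(x)=\binom xr\binom{x-L}{r}, \]
is the orthogonal polynomial of degree $r$ for the counting measure on $\{0,\dots,L-1\}$. By \cite[\S2.8]{Sze},
\[ \sum_{x=0}^{L-1}t(x)^2=\frac{L}{2r+1}\prod_{i=1}^r(L^2-i^2). \]
Since $G$ vanishes at $0,\dots,r-1$, we have
\[ |t(-1)|=r!\,|G(-1)|=\prod_{i=1}^r(L+i). \]
Take $p(j)=t(j-1)$. By the Cauchy--Schwarz inequality,
\[ \sum_{j=1}^L|p(j)|\le\frac{L}{\sqrt{2r+1}}\prod_{i=1}^r(L^2-i^2)^{1/2}, \]
and the lemma follows.
\end{proof}

For part (b) of the theorem, $p$ must in addition be very small near $L$.

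\begin{lem}\label{meixner}
Let $L\ge n$, $a\ge1$ and $r\ge0$ be integers with $a+r=n-1$. There are a real-rooted polynomial $p$ of degree $n-1$ and a number $\Sigma>0$ such that
\[ |p(0)|\ge\frac aL\exp\Big(\frac{ar}{2L}\Big)\,\Sigma,\qquad
\sum_{j=1}^L|p(j)|\le\Sigma,\qquad
\sum_{j=L-n+1}^L|p(j)|\le\Big(\frac{en}{L}\Big)^a\Sigma. \]
\end{lem}

\begin{proof}
Put $\rho=e^{-a/L}$. The Meixner polynomial
\[ q(x)=\sum_{i=0}^r\binom ri\binom xi\big(1-\rho^{-1}\big)^i \]
is the orthogonal polynomial of degree $r$ for the weights $\rho^x$ on the nonnegative integers. By \cite[\S9.10]{KLS},
\[ \sum_{x\ge0}\rho^xq(x)^2=\frac{\rho^{-r}}{1-\rho}. \]
Since $\binom{-1}{i}=(-1)^i$, we have $q(-1)=\rho^{-r}$. Define
\[ p(j)=\Big(1-\frac jL\Big)^aq(j-1),\qquad \Sigma=\sum_{j\ge1}\rho^j\,|q(j-1)|. \]
The Cauchy--Schwarz inequality gives
\[ \Sigma\le\frac{\rho}{1-\rho}\,\rho^{-r/2}=\frac{\rho^{-r/2}}{e^{a/L}-1}\le\frac La\,\rho^{-r/2}. \]
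As $p(0)=\rho^{-r}$, the first inequality follows. The second holds because $(1-j/L)^a\le\rho^j$ for $1\le j\le L$. Finally, for $L-n+1\le j\le L$ we have $\rho^j\ge e^{-a}$, and so
\[ \Big(1-\frac jL\Big)^a\le\Big(\frac nL\Big)^a\le\Big(\frac{en}{L}\Big)^a\rho^j. \]
This gives the third inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Passing to a direct summand, we may assume that the factorization is reduced.

(a) By Lemma~\ref{section}, we may apply Proposition~\ref{basic}(a). The polynomial of Lemma~\ref{gram}, with $L=n\delta$, gives the first inequality of \eqref{mainA}. For the second, recall that $(1+u)/(1-u)\ge e^{2u}$ for $0\le u<1$. Hence
\[ \prod_{i=1}^{n-1}\Big(\frac{n\delta+i}{n\delta-i}\Big)^{1/2}\ge\exp\Big(\sum_{i=1}^{n-1}\frac{i}{n\delta}\Big)=\exp\Big(\frac{n-1}{2\delta}\Big), \]
while $\sqrt{2n-1}\ge\sqrt n$.

(b) Since $k$ is infinite, the ideal generated by $W$ and its partial derivatives has a reduction generated by a system of parameters $f$ \cite[Chapter~8]{HS}. As $R$ is Cohen--Macaulay, $\dim_kR/(f)=\mu(W)=\tau^n$. By Lemma~\ref{jacobian}, the $f_i$ lie in the annihilator. Proposition~\ref{basic}(b) and Lemma~\ref{meixner} therefore give
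\begin{equation}\label{last}
\frac aL\exp\Big(\frac{ar}{2L}\Big)\le2s^2+(2\tau)^n\Big(\frac{en}{L}\Big)^a
\end{equation}
for all $L$, $a$, $r$ as in that lemma.

Put $\ell=\log(2e\tau)$. Since $\tau\ge1$, we have $\ell\ge1+\log2>5/3$. If $n<\ell$, the right-hand side of \eqref{mainB} is less than $1$ and there is nothing to prove. Otherwise, choose
\[ a=n-\lfloor n/\ell\rfloor,\qquad r=\lfloor n/\ell\rfloor-1,\qquad L=\lfloor16\tau n\rfloor. \]
From $a\ge n(1-1/\ell)$ we get $n\log(2\tau)\le a\ell$, that is, $(2\tau)^n\le(2e\tau)^a$. Moreover, $L\ge15\tau n\ge2e^2\tau n$, so that $(en/L)^a\le(2e\tau)^{-a}$. The right-hand side of \eqref{last} is thus at most $2s^2+1\le3s^2$.

On the left-hand side, $a\ge2n/5$ gives $a/L\ge1/(40\tau)$, and $r\ge\max(0,\,n/\ell-2)$. Therefore
\[ 3s^2\ \ge\ \frac{1}{40\tau}\exp\Big(\frac{r}{80\tau}\Big)\ \ge\ \frac{e^{-1/40}}{40\tau}\exp\Big(\frac{n}{80\tau\ell}\Big). \]
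Since $e^{-1/40}/120>1/125$, this proves \eqref{mainB}.
\end{proof}

\end{document}
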